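\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\grad}{grad}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\K}{\mathbb K}

\begin{document}

\title{Biconservative hypersurfaces satisfying a polynomial curvature equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a rigidity criterion for biconservative hypersurfaces $M^n$ of
Euclidean spaces and spheres. It applies in every dimension and to every
polynomial equation in the shape operator and its covariant derivatives.
If $M^n$ satisfies such an equation and its mean curvature is not
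constant, then the highest weight part of the equation holds on one of
$n-1$ explicit models. None of the models can be omitted. It follows that
a biconservative hypersurface has constant mean curvature if it is of
finite type, if it is $r$-harmonic for some $r$, or if one power sum of
its principal curvatures is constant. We also determine all homogeneous
polynomial Weingarten equations that have a Euclidean biconservative
solution with non-constant mean curvature.
\end{abstract}

\maketitle

\section{Introduction}

The bienergy $E_2(\phi)=\frac12\int|\tau(\phi)|^2$ and its higher order
analogues go back to Eells and Lemaire \cite{EL}. Critical points of $E_2$
are called biharmonic maps. For an isometric immersion, the
Euler--Lagrange equation splits into a normal and a tangential part.
Following Caddeo, Montaldo, Oniciuc and Piu \cite{CMOP}, the immersion is
called \emph{biconservative} if the tangential part holds. For a
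hypersurface $M^n$ of a space form $N^{n+1}(c)$, with shape operator $A$
and mean curvature $H$, this means
\begin{equation}\label{bic}
A\grad H=-\frac n2H\grad H .
\end{equation}
Hypersurfaces of constant mean curvature (CMC) satisfy \eqref{bic}, but
there are many other solutions.

Much of the work on the subject asks whether \eqref{bic}, together with
one more curvature condition, forces $H$ to be constant. If the extra
condition is the normal biharmonic equation, this is the hypersurface case
of the conjectures of Chen \cite{Chen} and of Balmu\c s, Montaldo and
Oniciuc \cite{BMO}. After results in low dimensions \cite{HV,FHZ}, it was
settled for $c\le0$ by Wang \cite{Wang} and by Fu, Hong and Yang
\cite{FHY}. Fetcu and Oniciuc \cite{FO} proposed the condition of constant
scalar curvature, which links the question to Chern's conjecture. Fu,
Hong, Yang and Zhan \cite{FHYZ} proved that $H$ is then constant for
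$n=3$, and found that for $n=4$ the only exceptions are rotational, with
$-\lambda_1=\lambda_2=\lambda_3=\lambda_4$. Gupta and Arvanitoyeorgos
\cite{GA} treated constant $|A|^2$ when there are at most four distinct
principal curvatures. Each of these proofs depends on the particular
condition. This suggests the following question.

\medskip
\noindent\textbf{Problem.} Which curvature equations can a non-CMC
biconservative hypersurface satisfy?
\medskip

We give one criterion for all polynomial equations, of any order. A
\emph{curvature polynomial} is a real linear combination $\mathcal T$ of
tensors formed from the metric and $A,\nabla A,\nabla^2A,\dots$ by tensor
products, permutations and contractions. Give $\nabla^kA$ the weight $k+1$
and the metric the weight $0$, and write
$\mathcal T=\mathcal T_w+\mathcal T_{w-1}+\dots+\mathcal T_0$ according to
weight.

For $1\le p\le n-1$, let $\mathcal M_p$ be
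$(0,\infty)\times\mathbb R^{n-1}$, with coordinates $(t,x_2,\dots,x_n)$,
equipped with the metric and the imaginary endomorphism
\begin{equation}\label{model}
\begin{aligned}
g_p&=dt^2+t^{\frac6{p+3}}\sum_{j=2}^{p+1}dx_j^2+\sum_{j=p+2}^ndx_j^2,\\
A_p&=\frac{\ii}{(p+3)t}\,
\mathrm{diag}(p,\underbrace{-3,\dots,-3}_{p},0,\dots,0),
\qquad \ii=\sqrt{-1}.
\end{aligned}
\end{equation}
A curvature polynomial is evaluated on $\mathcal M_p$ by substituting
$(g_p,A_p)$, all contractions being complex bilinear.

\begin{theorem}\label{T1}
Let $M^n$, $n\ge2$, be a connected biconservative hypersurface in
$N^{n+1}(c)$, $c\ge0$, on which a curvature polynomial
$\mathcal T=\mathcal T_w+\dots+\mathcal T_0$ vanishes. Then either $M^n$
is CMC, or $\mathcal T_w$ vanishes on $\mathcal M_p$ for some
$p\in\{1,\dots,n-1\}$.
\end{theorem}

The theorem is local, and nothing is assumed about the number of distinct
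principal curvatures. For equations without derivatives it gives:

\begin{corollary}\label{C1}
Let $F$ be a non-zero real symmetric polynomial in $n$ variables, with
homogeneous part of highest degree $F_w$. If the principal curvatures of a
connected non-CMC biconservative hypersurface in $N^{n+1}(c)$, $c\ge0$,
satisfy $F=0$, then
\begin{equation}\label{test}
F_w(-p,\underbrace{3,\dots,3}_{p},0,\dots,0)=0
\quad\text{for some }1\le p\le n-1 .
\end{equation}
If $c=0$ and $F$ is homogeneous, such a hypersurface exists if and only if
\eqref{test} holds.
\end{corollary}

\begin{corollary}\label{C2}
A connected biconservative hypersurface in $N^{n+1}(c)$, $c\ge0$, is CMC
if any one of the functions $\tr A^k$ $(k\ge2)$, $|\nabla^kA|^2$
$(k\ge0)$, $|\nabla^k\mathrm{Ric}|^2$ $(k\ge0)$ is constant.
\end{corollary}

In particular, for $c\ge0$ the result of \cite{GA} holds with any number
of principal curvatures. So Chern's problem for biconservative
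hypersurfaces with constant $|A|^2$ is the same as for CMC hypersurfaces,
in every dimension.

Our second theorem concerns equations of arbitrarily high order. A
hypersurface of $\mathbb R^{n+1}$ or of
$\mathbb S^{n+1}\subset\mathbb R^{n+2}$ is of \emph{finite type} if its
position vector is a finite sum of eigenfunctions of the Laplacian
\cite{Chen}. It is \emph{$r$-harmonic} if the immersion is a critical
point of the $r$-energy \cite{Maeta,BMOR}. In Euclidean space this means
that $\Delta^r$ annihilates the position vector. Non-minimal $r$-harmonic
Euclidean submanifolds do exist \cite{FLY}.

\begin{theorem}\label{T2}
Let $M^n$ be a connected biconservative hypersurface of $\mathbb R^{n+1}$
or $\mathbb S^{n+1}$. If $M^n$ is of finite type, or $r$-harmonic for some
$r\ge2$, then it is CMC.
\end{theorem}

For $r=2$ in Euclidean space this is the result of \cite{Wang,FHY} quoted
above. For $r=2$ in the sphere it is the hypersurface case of the
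constant mean curvature conjecture of \cite{BMO}.

The proof starts from the known ordinary differential equations along the
gradient lines of $H$ \cite{FHZ,FHYZ}, and from their quadratic first
integrals \cite{FHY,FHY2}. We do not eliminate variables. Instead we
construct a valuation of the field of functions of the complexified
profile curve, at which the curvature is infinite and the normal direction
of the level sets becomes isotropic. There all derivatives along the level
sets are negligible, and the equation degenerates to one on a model. The
analysis of leading terms at a pole is in the tradition of Kovalevskaya
and Painlev\'e. A different use of complex poles appears in Wang's work on
biharmonic surfaces \cite{Wang2}.

\begin{remark}\label{R1}
No model can be omitted from Theorem \ref{T1}; see Section 6.
\end{remark}

\begin{remark}
For constant scalar curvature, $F_w=(\tr A)^2-\tr A^2$, and the left side
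of \eqref{test} is $3p(p-3)$. This explains why the exception of
\cite{FHYZ} first occurs for $n=4$.
\end{remark}

\begin{remark}
We do not classify the solutions of an equation that passes the test, and
we prove nothing about Chern's conjecture for CMC hypersurfaces.
Hyperbolic space is not covered, because we use the positivity of the form
\eqref{q} below.
\end{remark}

Section 2 sets up the differential system and the profile curve. In
Section 3 we construct the valuation. Section 4 proves Theorem \ref{T1}
and its corollaries, Section 5 proves Theorem \ref{T2}, and Section 6
verifies Remark \ref{R1}.

\section{Preliminaries}

By scaling we take $c\in\{0,1\}$. The Gauss and Codazzi equations are
\begin{align}
R(X,Y)Z&=c\big(\langle Y,Z\rangle X-\langle X,Z\rangle Y\big)
+\langle AY,Z\rangle AX-\langle AX,Z\rangle AY,\label{gauss}\\
(\nabla_XA)Y&=(\nabla_YA)X.\label{codazzi}
\end{align}
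Until the end of the proof of Theorem \ref{T1}, $M^n$ is a non-CMC
biconservative hypersurface and $\lambda=-nH/2$. The indices $j,l,m$ run
from $2$ to $n$. The following lemma is essentially known
\cite{FHZ,FHYZ,FHY2}. We prove it in the form that we need.

\begin{lemma}\label{L1}
An open subset of $M^n$ has the form $(-\epsilon,\epsilon)\times L$, with
points $(t,y)$, and carries an orthonormal frame
$e_1=\partial_t,e_2,\dots,e_n$ with the following properties.
\begin{enumerate}
\item $\lambda=\lambda(t)$ is real analytic and non-constant,
$Ae_1=\lambda e_1$ and $Ae_j=\lambda_je_j$.
\item The frame is parallel along $e_1$ and $\nabla_{e_j}e_1=\omega_je_j$.
With $'=\partial_t$,
\begin{equation}\label{ode}
\lambda_j'=-(\lambda_j-\lambda)\omega_j,\qquad
\omega_j'=-\omega_j^2-\lambda\lambda_j-c,\qquad
\sum_j\lambda_j=-3\lambda .
\end{equation}
\item Define $\ell_j$ by $\ell_j'=\omega_j\ell_j$ and $\ell_j(0,y)=1$.
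There are vector fields $E_j$ and functions $\Gamma_{jl}^m$ on $L$ such
that
\begin{equation}\label{conn}
e_j=\frac{E_j}{\ell_j},\qquad
\nabla_{e_j}e_l=-\delta_{jl}\omega_je_1
+\frac1{\ell_j}\sum_m\Gamma_{jl}^m(y)e_m .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Work on an open set where $Z=\grad\lambda\ne0$ and the principal
curvatures have constant multiplicities. Put $B=\nabla Z$. Differentiating
$AZ=\lambda Z$ and using \eqref{codazzi} gives
\[
(\nabla_ZA)X=\langle Z,X\rangle Z-(A-\lambda)BX .
\]
By symmetry, $AB=BA$. The trace of this identity over the
$\lambda$-eigenspace, of dimension $d$ say, is $d|Z|^2=|Z|^2$. So
$\lambda$ is simple, and $BZ$ is a multiple of $Z$. Hence $e_1=Z/|Z|$ is
geodesic and $|Z|$ is locally constant on the level sets of $\lambda$. The
flow of $e_1$, started from a piece $L$ of a level set, gives the product
structure, with $\lambda=\lambda(t)$.

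On $e_1^\perp$ the operator $W=\nabla e_1=B/|Z|$ commutes with $A$. By the
identity above and \eqref{gauss},
\[
\nabla_{e_1}A=-(A-\lambda)W,\qquad \nabla_{e_1}W=-W^2-\lambda A-c .
\]
After shrinking $L$, choose a smooth orthonormal frame $E_j$ on $L$ that
diagonalizes $A$ and $W$, and let $e_j$ be its parallel transport along
$e_1$. By uniqueness for these equations, $A$ and $W$ stay diagonal. Since
$\tr A=-2\lambda$, we get \eqref{ode}. This is a closed polynomial system,
so its solutions are analytic in $t$.

Extend $E_j$ independently of $t$. Then $\nabla_{e_1}E_j=WE_j$, so
$E_j=\ell_je_j$. Finally,
$\partial_t\langle\nabla_{E_j}e_l,e_m\rangle
=\langle R(e_1,E_j)e_l,e_m\rangle=0$ by \eqref{gauss}.
\end{proof}

We allow $\lambda_j$ and $\omega_j$ to depend on $y$.

Let $x(t)$ be a unit speed curve of geodesic curvature $\lambda(t)$, in
$\mathbb R^2$ if $c=0$ and in $\mathbb S^2\subset\mathbb R^3$ if $c=1$. We
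call it the \emph{profile curve}. Its frame satisfies
\[
x'=T,\qquad T'=\lambda N-cx,\qquad N'=-\lambda T .
\]
Let $\mathcal L$ be the three-dimensional space of real affine functions
on $\mathbb R^2$ if $c=0$, and of real linear functions on $\mathbb R^3$
if $c=1$. For $\ell\in\mathcal L\otimes\mathbb C$ we also write $\ell$ for
$\ell(x(t))$, and we put $\ell_T=d\ell(T)$ and $\ell_N=d\ell(N)$. Then
\begin{equation}\label{lin}
\ell'=\ell_T,\qquad \ell_T'=\lambda\ell_N-c\ell,\qquad
\ell_N'=-\lambda\ell_T ,
\end{equation}
and every solution of \eqref{lin} arises from exactly one $\ell$. The
quadratic form
\begin{equation}\label{q}
q(\ell)=\ell_T^2+\ell_N^2+c\ell^2
\end{equation}
does not depend on $t$. It is positive on every non-constant
$\ell\in\mathcal L$.

Take the solution of \eqref{lin} with initial value
$(1,\omega_j(0,y),-\lambda_j(0,y))$. Its ratios $\ell_T/\ell$ and
$-\ell_N/\ell$ satisfy the first two equations of \eqref{ode}. So we may
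regard $\ell_j$ as a smooth map $y\mapsto\ell_j(y)\in\mathcal L$, with
\[
\omega_j=\frac{(\ell_j)_T}{\ell_j},\qquad
\lambda_j=-\frac{(\ell_j)_N}{\ell_j}.
\]
Put $f_\pm=T\mp\ii N$ and
\[
\varphi_j=\omega_j+\ii\lambda_j=\frac{d\ell_j(f_+)}{\ell_j},\qquad
\psi_j=\omega_j-\ii\lambda_j=\frac{d\ell_j(f_-)}{\ell_j}.
\]
Then
\begin{gather}
\varphi_j'=(\ii\lambda-\omega_j)\varphi_j-c,\qquad
\psi_j'=-(\ii\lambda+\omega_j)\psi_j-c,\label{phi}\\
\varphi_j\psi_j+c=q(\ell_j)/\ell_j^2.\label{norm}
\end{gather}
The entries of $f_+\otimes f_-$ are polynomials in $x$. Explicitly, if
$\ell_j=a_j\cdot x$ in the case $c=1$, then
\begin{equation}\label{prod}
\varphi_j\psi_l=\frac{\mathrm{const}}{\ell_j\ell_l}\quad(c=0),\qquad
\varphi_j\psi_l=\frac{a_j\cdot a_l\pm\ii\det(a_j,a_l,x)}{\ell_j\ell_l}-1
\quad(c=1).
\end{equation}

\section{The complexified profile curve}

Inside the field of meromorphic germs at $t=0$, let $\K_0$ be generated
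over $\mathbb C$ by the coordinates of $x$, and let $\K$ be generated by
those of $x$, $T$ and $N$. For each fixed $y$, the germs
$\ell_j,\omega_j,\lambda_j$ lie in $\K$. Hence $\lambda\in\K$, and $\K$ is
closed under $\partial_t$. Neither field depends on $y$.

All valuations will be trivial on $\mathbb C$. Given a valuation with ring
$\mathcal O$ and maximal ideal $\mathfrak m$, we write $u\preceq v$ or
$u=O(v)$ if $u\in v\mathcal O$, and $u\prec v$ or $u=o(v)$ if
$u\in v\mathfrak m$. We write $u\asymp v$ if $u\preceq v\preceq u$, and
then say that $u$ and $v$ have the same size. Finally, $u\sim v$ means
$u=v+o(v)$. For fixed $y$, let $\Phi$ be an element of largest size among
the $\varphi_j$, and $\Psi$ one among the $\psi_j$.

\begin{proposition}\label{P}
There is a valuation of $\K$ such that, for every $y\in L$, the elements
$\Phi$ and $\Psi$ have different sizes and the larger one is $\succ1$.
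\end{proposition}

The field $\K_0$ has transcendence degree $1$ or $2$. So the proposition
follows from the next three lemmas. Note that $\lambda\succ1$ implies that
$\Phi\succ1$ or $\Psi\succ1$, by the last equation of \eqref{ode}.

\begin{lemma}
Proposition \ref{P} holds if $\K$ is not algebraic over $\K_0$.
\end{lemma}

\begin{proof}
Some coordinate of $f_+$ or $f_-$, say of $f_+$, is transcendental over
$\K_0$. Choose a valuation, trivial on $\K_0$, for which this coordinate
is $\succ1$. Since $f_+\otimes f_-$ has entries in $\K_0$, all coordinates
of $f_-$ are $\prec1$. Thus $\Psi\prec1$ for every $y$. Some $\lambda_j$
is non-zero, and for this index $\varphi_j\psi_j=\omega_j^2+\lambda_j^2$
is a non-zero element of $\K_0$. Hence $\varphi_j\succ1$.
\end{proof}

\begin{lemma}
Proposition \ref{P} holds if $\K$ is algebraic over $\K_0$ and has
transcendence degree $2$.
\end{lemma}

\begin{proof}
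Here $\K_0$ is the function field of the complex projective plane if
$c=0$, and of the projective closure of the quadric $x\cdot x=1$ if $c=1$.
Since $\lambda\notin\mathbb C$, some coefficient of its minimal polynomial
over $\K_0$ has a pole along an irreducible curve $C$. Therefore the order
along $C$ extends to a valuation of $\K$ with $\lambda\succ1$.

Fix $y$ and suppose that $\Phi\asymp\Psi$. Then $\Phi\Psi\succ1$. The
functions \eqref{prod} have no pole along the curve at infinity. So $C$ is
a component of the affine zero set of one of the $\ell_j$, which we call
$\ell$. In particular $x\preceq1$, $\ell\prec1$ and $q(\ell)>0$. Let
$p\ge1$ be the number of the $\ell_j$ that are proportional to $\ell$. The
others do not vanish on $C$, so they are $\asymp1$.

Let $\nabla\ell$ be the gradient of $\ell$ on the surface, and let $J$ be
the rotation with $JT=N$. Both $\nabla\ell$ and $J\nabla\ell$ are
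polynomial in $x$, and
\[
d\ell(f_+)\,d\ell(f_-)=q(\ell)-c\ell^2\asymp1,\qquad
f_\pm=\frac{d\ell(f_\pm)}{q(\ell)-c\ell^2}\,
(\nabla\ell\mp\ii J\nabla\ell).
\]
It follows that $f_\pm\preceq d\ell(f_\pm)$, so that
$\Phi\asymp d\ell(f_+)/\ell$ and $\Psi\asymp d\ell(f_-)/\ell$. Our
assumption now gives $d\ell(f_\pm)\asymp1$, and hence $T,N\preceq1$. Put
$\omega=\ell_T/\ell$ and $\kappa=-\ell_N/\ell$. By \eqref{ode},
\[
\lambda\sim-\frac p3\kappa,\qquad 1\prec\kappa\preceq\frac1\ell,\qquad
\kappa'=-\Big(1+\frac p3+o(1)\Big)\omega\kappa .
\]

Choose $s\in\K_0$ such that $(\ell,s)$ are local coordinates at a general
point of $C$. Then $s'=ds(T)\preceq1$. Expand the elements of $\K$ as
Puiseux series in $\ell$ with coefficients algebraic over $\mathbb C(s)$,
and let $\ord$ denote the leading exponent. Since
$\partial_t=\omega\ell\,\partial_\ell+s'\partial_s$,
\[
u'=(\ord u+o(1))\,\omega u+O(u)\qquad(0\ne u\in\K).
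\]
If $\omega\succ1$, we obtain $\ord\kappa=-1-p/3$, which contradicts
$\kappa\preceq1/\ell$. If $\omega\preceq1$, then $\omega'\preceq1$, and
$\lambda\kappa=-\omega'-\omega^2-c\preceq1$. This is again a
contradiction.
\end{proof}

\begin{lemma}
Proposition \ref{P} holds if $\K$ has transcendence degree $1$.
\end{lemma}

\begin{proof}
Now $\K$ is the function field of a compact Riemann surface. Take the
valuation at a pole of $\lambda$, with local parameter $s\in\K$, and put
$\eta=s'/s$. Then
\begin{equation}\label{der}
u'=(\ord u+o(1))\,\eta u\qquad(0\ne u\in\K).
\end{equation}
Fix $y$. Since $\omega_j=\ell_j'/\ell_j$, we have $\omega_j\preceq\eta$.
If $\lambda\succ\eta$, then \eqref{phi} gives $\lambda\varphi_j\preceq1$
and $\lambda\psi_j\preceq1$. So all $\lambda_j\prec1$, which is
impossible. Thus $1\prec\lambda\preceq\eta$.

Divide $\ord$ by a positive integer and multiply $\eta$ by the same
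integer, so that $\ord\eta=-1$. Formula \eqref{der} is unchanged, and
$\ord\lambda=-\alpha$ with $0<\alpha\le1$.

\textbf{Case 1.} $\alpha=1$. Write $\lambda\sim a\eta$ with
$0\ne a\in\mathbb C$, and $\rho_j=\ord\ell_j\in\mathbb Q$. Then
$\omega_j=(\rho_j+o(1))\eta$. From
$\lambda\lambda_j=-\omega_j'-\omega_j^2-c$ we get $\lambda_j\preceq\eta$.
So the larger of $\Phi$ and $\Psi$ is $\asymp\eta$.

Suppose that $\Phi\asymp\Psi$, say $\varphi_j\asymp\psi_l\asymp\eta$. The
leading terms of \eqref{phi} give
\[
\rho_j=1+\ii a,\qquad \rho_l=1-\ii a .
\]
These are distinct real numbers with sum $2$. So one of the two functions,
call it $\ell_m$, has order greater than $1$. By \eqref{norm},
$q(\ell_m)\preceq\ell_m^2\eta^2\prec1$. But $\ell_m$ is real and
non-constant, so $q(\ell_m)$ is a positive number. This contradiction
proves the lemma in Case 1.

\textbf{Case 2.} $0<\alpha<1$. We show that this case does not occur. Let
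$0\ne\ell\in\mathcal L\otimes\mathbb C$, and let $u$ be the largest of
$\ell,\ell_T,\ell_N$. By \eqref{lin}, $u'\preceq\lambda u\prec\eta u$, so
$\ord u=0$. Hence evaluation of $(\ell,\ell_T,\ell_N)$ at $s=0$ is an
isomorphism $\mathcal L\otimes\mathbb C\to\mathbb C^3$. Let $X$ and $Y$
correspond to $(0,1,0)$ and $(0,0,1)$. They are orthonormal for $q$. From
\eqref{lin} and \eqref{der},
\[
X\sim\frac1\eta,\qquad
-X_N\sim Y_T\sim\frac{\lambda}{(1-\alpha)\eta},\qquad
Y\sim\frac{\lambda}{(1-\alpha)(2-\alpha)\eta^2}.
\]

Let $I$ be the set of $j$ with $\ell_j\prec1$. For $j\notin I$ we have
$\lambda_j\preceq1$. For $j\in I$, the function $\ell_j$ is proportional
either to $Y$ or to $X-k_jY$ with $k_j\in\mathbb C$. In the second case
\begin{equation}\label{exp}
\lambda_j=\frac{k_jY_N-X_N}{X-k_jY}
=k_j\frac{Y_N}{X}
+\Big(\frac1{1-\alpha}+\frac{k_j^2}{(1-\alpha)(2-\alpha)}+o(1)\Big)\lambda,
\end{equation}
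where $Y_N/X\sim\eta$. In the first case $\lambda_j=-Y_N/Y\succ\eta$.
These last values are all equal, so they cannot cancel in
$\sum\lambda_j=-3\lambda$. Thus the first case does not occur. Summing
\eqref{exp} now gives
\begin{equation}\label{sums}
\sum_{j\in I}k_j=0,\qquad
\frac{|I|}{1-\alpha}
+\frac{\sum_{j\in I}k_j^2}{(1-\alpha)(2-\alpha)}=-3 .
\end{equation}

To contradict \eqref{sums}, it suffices to show that the $k_j$ are real.
If the $\ell_j$ with $j\in I$ are all proportional, then all $k_j$ are
zero. Otherwise they span a real plane whose complexification is
$\mathbb CX+\mathbb CY$. This plane contains no non-zero constant, so $q$
is positive definite on it. In a real orthonormal basis we may write
\[
X=(\cos\theta,\sin\theta),\qquad Y=(-\sin\theta,\cos\theta),\qquad
\ell_j\in\mathbb R\,(\cos\theta_j,\sin\theta_j),
\]
with $\theta\in\mathbb C$ and $\theta_j\in\mathbb R$. Then
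$k_j=\tan(\theta-\theta_j)$, whose imaginary part has the sign of
$\mathrm{Im}\,\theta$. Since $\sum k_j=0$, the angle $\theta$ is real, and
so are the $k_j$.
\end{proof}

\section{Biconservative hypersurfaces with a curvature equation}

Fix the valuation of Proposition \ref{P}. We first choose a point of $L$
at which derivatives along $L$ can be controlled.

\begin{lemma}\label{L2}
After $L$ is replaced by a non-empty open subset, the following holds. Let
$V_j\subset\mathcal L$ be the span of $\{\ell_j(y):y\in L\}$. Then for all
$y\in L$ and $\ell\in V_j$,
\[
\ell\preceq\ell_j(y),\qquad d\ell(f_\pm)\preceq d\ell_j(y)(f_\pm).
\]
\end{lemma}

\begin{proof}
Non-zero elements of different sizes are linearly independent over
$\mathbb C$. So only finitely many sizes occur in a finite-dimensional
subspace of $\K$, and the elements smaller than a given size form a
subspace. Hence the set of $y$ at which $\ell_j(y)$ has maximal size is
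non-empty and open. Restrict to this set. Then do the same in turn for the
other indices and for the $d\ell_j(y)(f_\pm)$. At the end all these sizes
are independent of $y$, and the claim follows by linearity.
\end{proof}

Consider the algebra of functions on $(-\epsilon,\epsilon)\times L$
generated over $C^\infty(L)$ by
\begin{equation}\label{gen}
\frac{\ell}{\ell_j}\quad(\text{weight }0),\qquad
\frac{\ell_T}{\ell_j},\quad\frac{\ell_N}{\ell_j},\quad\frac1{\ell_j}
\quad(\text{weight }1),
\end{equation}
where $\ell\in V_j$ and $2\le j\le n$. Let $\mathcal S_w$ be the
$C^\infty(L)$-span of the monomials of weight at most $w$, with
$\mathcal S_{-1}=0$. Then $\omega_j,\lambda_j\in\mathcal S_1$. Put
\[
\mathcal N_w=\mathcal S_{w-1}+\sum_j\frac1{\ell_j}\,\mathcal S_{w-1}.
\]
Let $D$ be the derivation of the polynomial ring in the $2n-2$ variables
$\omega_j,\lambda_j$ that is given by \eqref{ode} with $c=0$ and
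$\lambda=-\frac13\sum\lambda_j$. It raises degrees by one.

\begin{lemma}\label{L3}
Each component of $\mathcal T=\mathcal T_w+\dots+\mathcal T_0$ in the
frame $e_1,\dots,e_n$ is congruent modulo $\mathcal N_w$ to a real
homogeneous polynomial $P(\omega_j,\lambda_j)$ of degree $w$. The
polynomials $P$ can be chosen so that the following hold.
\begin{enumerate}
\item If $\mathcal T=0$, then $D^kP\in\mathcal N_{w+k}$ for all $k\ge0$.
\item Let $\omega_j=3/((p+3)t)$ for any $p$ of the indices, let
$\omega_j=0$ for the others, and let $\lambda_j=-\ii\omega_j$. Then the
values of the $P$ are the components of $\mathcal T_w$ on $\mathcal M_p$,
in an orthonormal frame.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{lin}, $\partial_t\mathcal S_w\subset\mathcal S_{w+1}$. Since
$(1/\ell_j)'=-\omega_j/\ell_j$, also
$\partial_t\mathcal N_w\subset\mathcal N_{w+1}$. The map $E_l(\ell_j)$
takes values in $V_j$, so $E_l(\ell_j)/\ell_j\in\mathcal S_0$. The
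numerators in \eqref{gen} do not depend on $y$. Hence
$E_l\mathcal S_w\subset\mathcal S_w$, and
\[
e_l\mathcal S_w\subset\mathcal N_{w+1}.
\]
Moreover $\mathcal S_v\mathcal N_w\subset\mathcal N_{v+w}$, and
$\partial_tP\equiv DP$ modulo $\mathcal N_{w+1}$ for every homogeneous
polynomial $P$ of degree $w$.

By induction on $k$, the components of $\nabla^kA$ modulo
$\mathcal N_{k+1}$ can therefore be computed by the following rules:
$e_1$ acts as $D$, the $e_l$ act as zero, and the terms $\Gamma_{jl}^m$ in
\eqref{conn} are dropped. The results are real homogeneous polynomials of
degree $k+1$. Taking products and contractions gives $P$. The components
of $\mathcal T-\mathcal T_w$ lie in $\mathcal S_{w-1}\subset\mathcal N_w$.
Statement (1) follows by applying $\partial_t$ repeatedly to
$P\in\mathcal N_w$.

The functions in (2) solve \eqref{ode} with $c=0$ and
$\lambda=\ii p/((p+3)t)$. They are the connection coefficients of $g_p$
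and the eigenvalues of $A_p$ in the normalized coordinate frame, suitably
ordered. In that frame the rules above hold exactly. This proves (2).
\end{proof}

\noindent\textbf{The proof of Theorem \ref{T1}.}
Assume that $M^n$ is not CMC. Fix $y\in L$, and regard all functions as
elements of $\K$ by evaluating at $y$. Let $h$ be the larger of $\Phi$ and
$\Psi$. By Proposition \ref{P}, $h\succ1$ and $\varphi_j\psi_j\prec h^2$.

If $q(\ell_j)>0$, then \eqref{norm} gives $1/\ell_j\prec h$. If
$q(\ell_j)=0$, then $\ell_j=1$, and again $1/\ell_j\prec h$. By Lemma
\ref{L2}, the other generators in \eqref{gen} are $\preceq1$ in weight $0$
and $\preceq h$ in weight $1$. So every element of $\mathcal N_v$ is
$\prec h^v$. By Lemma \ref{L3},
\[
(D^kP)\Big(\frac{\omega_j}h,\frac{\lambda_j}h\Big)\prec1
\]
for every $k$ and every component $P$.

Pass to the residue field. We obtain a non-zero common zero of all the
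$D^kP$. It satisfies $\lambda_j=-\ii\omega_j$ for all $j$ if
$\Psi\prec\Phi$, and $\lambda_j=\ii\omega_j$ for all $j$ if
$\Phi\prec\Psi$. By the Nullstellensatz there is such a zero with complex
coordinates. The $D^kP$ are real, so after conjugation we may assume that
this zero is $(\omega_j,\lambda_j)=(b_j,-\ii b_j)$, with the $b_j$ not all
zero.

Every $P$ vanishes along the trajectory of $D$ through this point, since
the trajectory is analytic and all derivatives of $P$ vanish initially. By
\eqref{phi} with $c=0$, the relations $\lambda_j=-\ii\omega_j$ persist.
Hence
\[
\omega_j'=-\omega_j^2-\frac13\Big(\sum_l\omega_l\Big)\omega_j .
\]
Define $g$ and $z$ by $g'=-\frac13(\sum_l\omega_l)g$, $z'=g$, $g(0)=1$ and
$z(0)=0$. Then
\[
\omega_j=g\,\frac{b_j}{1+b_jz}.
\]
By homogeneity, $P$ vanishes at $\omega_j=b_j/(1+b_jz)$,
$\lambda_j=-\ii\omega_j$, identically in $z$.

Choose $l$ with $b_l\ne0$, multiply all coordinates by $(1+b_lz)/b_l$, and
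let $z\to-1/b_l$. In the limit $\omega_j=1$ if $b_j=b_l$, and $\omega_j=0$
otherwise. Let $p$ be the number of indices with $b_j=b_l$. By homogeneity
and Lemma \ref{L3}(2), $\mathcal T_w$ vanishes on $\mathcal M_p$. \qed

\medskip
\noindent\textbf{The proof of Corollaries \ref{C1} and \ref{C2}.}
A symmetric polynomial in the principal curvatures is a polynomial in the
$\tr A^k$, and its weight is its degree. So \eqref{test} follows from
Theorem \ref{T1} and \eqref{model}. The converse for $c=0$ follows from
the examples of Section 6.

For $\tr A^k=\mathrm{const}$, condition \eqref{test} reads
$(-p)^k+3^kp=0$. This requires that $k$ be odd and $p^{k-1}=3^k$. Then
$k-1$ divides $k$, which is impossible for $k\ge3$.

The part of highest weight of $\mathrm{Ric}$ is $(\tr A)A-A^2$. On
$\mathcal M_p$ the tensors $\ii A_p$ and $(\tr A_p)A_p-A_p^2$ are real.
Their $(e_1,e_1)$ components are non-zero multiples of $t^{-1}$ and
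$t^{-2}$. Hence their covariant derivatives of every order are real and
non-zero. So the parts of highest weight of $|\nabla^kA|^2$ and
$|\nabla^k\mathrm{Ric}|^2$ vanish on no model. \qed

\section{Hypersurfaces of finite type and $r$-harmonic hypersurfaces}

Let $\xi$ be the unit normal and $\tau=(\tr A)\xi$ the tension field. The
ambient connection on $TM\oplus\mathbb R\xi$ is
\begin{equation}\label{bar}
\overline\nabla_X(Y+b\xi)=\nabla_XY-bAX+\big(Xb+\langle AX,Y\rangle\big)\xi .
\end{equation}
Put $\overline\Delta=\tr\overline\nabla^2$. The tangential and normal
parts of $\overline\Delta^k\tau$ are curvature polynomials of weight
$2k+1$. Formula \eqref{bar} also defines them on the models. The proof of
Theorem \ref{T1} applies verbatim to a pair of equations, with the same
$p$ for both, since it treats all components at once.

\begin{lemma}\label{L4}
On $\mathcal M_p$ we have $\overline\Delta^k\tau\ne0$ for every $k\ge0$.
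\end{lemma}

\begin{proof}
Put $\sigma=p/(p+3)\in(0,1)$. Then $\lambda=\ii\sigma/t$,
$\lambda_j=-\ii\omega_j$ and $\sum\omega_j=3\sigma/t$. For a section
$U=a(t)e_1+b(t)\xi$ define $[U]=t^{-\sigma}(a+\ii b)$. By \eqref{bar},
\[
[\overline\nabla_{e_1}U]=[U]',\qquad
\overline\nabla_{e_j}U=\omega_j(a+\ii b)e_j,\qquad
\overline\nabla_{e_j}e_j=-\omega_j(e_1+\ii\xi).
\]
So $\overline\Delta U$ is a section of the same kind. Since
$[e_1+\ii\xi]=0$,
\[
[\overline\Delta U]=[U]''+\frac{3\sigma}t[U]' .
\]
Now $\tau=-2\lambda\xi$ has $[\tau]=2\sigma t^{-1-\sigma}$. Therefore
\[
[\overline\Delta^k\tau]=2\sigma\,t^{-1-\sigma-2k}
\prod_{\nu=0}^{k-1}(2\nu+1+\sigma)(2\nu+2-2\sigma)\ne0 .\qedhere
\]
\end{proof}

\noindent\textbf{The proof of Theorem \ref{T2}.}
In a space form, the $r$-harmonic equation \cite{Maeta,BMOR} expresses
$\overline\Delta^{r-1}\tau$ as a sum of terms that contain the ambient
curvature tensor. Each of these is $c$ times an expression of weight
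$2r-3$. So the part of highest weight is $\overline\Delta^{r-1}\tau$.

If $M^n$ is of finite type, its position vector $\phi$ satisfies
$Q(\Delta)\phi=0$ for a real monic polynomial $Q$ of degree $d\ge1$, where
$\Delta=\mathrm{div}\grad$. We have $\Delta\phi=\tau-nc\phi$. For $c=0$
the Euclidean derivative is $\overline\nabla$. For $c=1$, the derivative
of $Y+b\xi+v\phi$ in the direction $X$ is
\[
\overline\nabla_X(Y+b\xi)+(Xv)\phi+vX-\langle X,Y\rangle\phi ,
\]
and the last two terms do not raise the weight. In both cases, the part of
highest weight of the $TM\oplus\mathbb R\xi$ component of $Q(\Delta)\phi$
is $\overline\Delta^{d-1}\tau$.

The result now follows from Theorem \ref{T1} and Lemma \ref{L4}. \qed

\section{A final remark}

We verify Remark \ref{R1} and the converse in Corollary \ref{C1}, using
the known rotational biconservative hypersurfaces (see \cite{FO}). Fix
$1\le p\le n-1$. Let $(\rho(t),z(t))$ be a unit speed plane curve with
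$\rho>1$ and
\[
z'=\rho^{-p/3},\qquad \rho'=\sqrt{1-\rho^{-2p/3}} .
\]
Consider the hypersurface of $\mathbb R^{n+1}$ given by
\[
(t,u,v)\longmapsto\big(\rho(t)u,\,z(t),\,v\big),\qquad
u\in\mathbb S^p,\quad v\in\mathbb R^{n-1-p}.
\]
Put $\kappa=z'/\rho=\rho^{-1-p/3}$. The principal curvatures are
$z''/\rho'=-p\kappa/3$ in the direction $\partial_t$, $\kappa$ with
multiplicity $p$, and $0$ with multiplicity $n-1-p$. Thus $nH=2p\kappa/3$
is a non-constant function of $t$, and \eqref{bic} holds.

The principal curvatures are proportional to
$(-p,3,\dots,3,0,\dots,0)$. So the hypersurface satisfies every
homogeneous symmetric equation that holds at this point. This completes
the proof of Corollary \ref{C1}. In particular it satisfies
\[
4p\,\tr A^2=(p+9)(\tr A)^2 ,
\]
and this equation holds on $\mathcal M_{p'}$ only for $p'=p$. Hence
$\mathcal M_p$ cannot be omitted from Theorem \ref{T1}.

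\end{document}
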